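\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmI}{\mathrm{I}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\hord}{\mathrm{h}^{\mathrm{ord}}}
\newcommand{\m}{\mathrm{m}}
\newcommand{\bx}{\mathbf{x}}
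\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\dom}{\mathrm{dom}\,}
\newcommand{\Prob}{\mathrm{Prob}}
\renewcommand{\O}{\Omega}
\renewcommand{\S}{\Sigma}
\newcommand{\s}{\sigma}
\renewcommand{\k}{\kappa}
\newcommand{\eps}{\varepsilon}
\renewcommand{\t}{\widetilde}
\newcommand{\step}[1]{\vspace{7pt}\emph{#1.}\quad}

\begin{document}

\title[Model spaces over free and surface groups]{The size of model spaces over free groups and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated free group or the fundamental group of a closed orientable surface of genus at least two, and let $\mu$ be a $G$-process with a finite alphabet. We prove that, outside a proportion $e^{-Kn}$ of the actions of $G$ on $n$ points, where $K$ is arbitrary, an action with one sufficiently good model for $\mu$ has $e^{(h\pm\eps)n}$ good models. The rate $h$ depends only on $\mu$: it is the entropy of the present given the past, minimized over invariant random orders on $G$. Hence, along any random sofic approximation with at most exponential density, sofic entropy and model-measure sofic entropy are each either $h$ or $-\infty$.

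We deduce that uniformly random covers of a closed surface converge in the local-global sense, and that along them sofic entropy is additive and always equals model-measure sofic entropy.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. In this paper a \textbf{$G$-process} is a random element $x = (x_g)_{g\in G}$ of $\X^G$, where $\X$ is a finite set, whose law $\mu$ is invariant under left translation. We also refer to $\mu$ itself as a process.

Let $\s$ be an action of $G$ on $V = \{1,\dots,n\}$, written on the right. The \textbf{name} of $\bx\in\X^V$ at $v$ is $\Pi^\s_v(\bx) = (x_{vg})_{g\in G}$, and the \textbf{empirical distribution} $P^\s_\bx$ is the law of this name at a uniformly random $v$. For a weak$^\ast$ neighbourhood $U$ of $\mu$, the set of \textbf{good models} is
\[\O(U,\s) = \{\bx\in\X^V:\ P^\s_\bx\in U\}.\]
A sequence $\S = (\s_n)_n$ of such actions is a sofic approximation if every $g\neq e$ fixes $o(n)$ points. Bowen's sofic entropy~\cite{Bowen10} is then
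\[\rmh_\S(\mu) = \inf_U\limsup_{n\to\infty}\frac1n\log|\O(U,\s_n)|.\]

This quantity is $-\infty$ when there are no good models. Two basic questions concern the remaining case. The first is whether the value depends on $\S$~\cite[Problem 1]{Bowen--survey}. The second is whether it is additive under Cartesian products. To study additivity, Austin introduced the model-measure sofic entropy $\rmh^\m_\S$~\cite{Aus--add}, and he later expressed it through the Shannon entropies of measures on $\X^V$ that converge `locally and doubly empirically' to $\mu$~\cite{Aus--AEP}. He asked whether these invariants can have different non-negative values, and whether they coincide along some choice of $\S$~\cite[Questions 10.2--10.4]{Aus--add}.

We answer these questions for all sofic approximations by actions outside an extremely small exceptional family. \emph{Throughout, $G$ is either a free group of finite rank or the fundamental group of a closed orientable surface of genus at least two.} We write $\bbP_n$ for the uniform distribution on the actions of $G$ on $V$. In the second case this is the uniform distribution on labelled $n$-sheeted covers of the surface.

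\subsection{The number of good models}

Define the \textbf{order entropy} of $\mu$ by
\[\hord(\mu) := \inf_{\prec}\ \bbE_\prec\,\rmH\big(x_e\,\big|\,(x_g)_{g\prec e}\big).\]
The infimum runs over random total orders on $G$ that are independent of $x$ and whose laws are invariant under left translation. Over an amenable group every such order gives the Kolmogorov--Sinai entropy~\cite{Kie,AMR}.

\vspace{7pt}

\noindent\textbf{Theorem A.}\quad \emph{Let $\mu$ be a $G$-process, let $U_0$ be a neighbourhood of $\mu$, and let $\eps,K>0$. There are neighbourhoods $U'\subseteq U\subseteq U_0$ of $\mu$ such that, for all large $n$, both of the following hold with $\bbP_n$-probability at least $1-e^{-Kn}$:
\begin{itemize}
\item[i)] $|\O(U,\s)|\leq e^{(\hord(\mu)+\eps)n}$;
\item[ii)] if $\O(U',\s)\neq\emptyset$, then $|\O(U,\s)|\geq e^{(\hord(\mu)-\eps)n}$.
\end{itemize}
Moreover, $\hord(\mu\times\nu) = \hord(\mu)+\hord(\nu)$ for all processes $\mu$ and $\nu$.}

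\vspace{7pt}

This is an analog of the counting form of the Shannon--McMillan theorem. It needs no ergodicity, Markov or Gibbs assumption. It is proved for free groups in Sections~\ref{sec:order}--\ref{sec:lower} and for surface groups in Section~\ref{sec:surface}.

\subsection{Consequences for sofic entropy}

Since $K$ is arbitrary, Theorem A survives any exponential change of measure. Call a random sequence of actions $(\s_n)_n$ \textbf{tame} if the law of $\s_n$ is at most $e^{Kn}\bbP_n$ for some fixed $K$. For example, one may condition $\bbP_n$ on any event of probability $e^{-O(n)}$, such as the existence of a colouring that a uniformly random action would not have.

\vspace{7pt}

\noindent\textbf{Theorem B.}\quad \emph{A tame sequence $\S$ is almost surely a sofic approximation with the following property. For every $G$-process $\mu$, each of $\rmh_\S(\mu)$ and $\rmh^\m_\S(\mu)$ is either $\hord(\mu)$ or $-\infty$. In particular,
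\[\rmh_\S(\mu\times\nu) = \rmh_\S(\mu)+\rmh_\S(\nu)\]
whenever the left-hand side is not $-\infty$. The same holds along every subsequence of $\S$.}

\vspace{7pt}

Topological entropy behaves differently. Airey, Bowen and Lin~\cite{ABL} obtained two positive topological sofic entropies for one subshift, over a free product of finite groups, by comparing a uniform model with a planted one. For our groups, Theorem B shows that no such comparison can separate the entropies of a measure.

\subsection{Uniformly random covers}

Theorem A does not say when good models exist. Under $\bbP_n$ itself, their existence obeys a zero-one law.

\vspace{7pt}

\noindent\textbf{Theorem C.}\quad \emph{Every $G$-process $\mu$ satisfies one of the following:
\begin{itemize}
\item[i)] for every neighbourhood $U$ there is $c>0$ such that
\[\bbP_n\{\O(U,\s)=\emptyset\}\leq e^{-cn}\quad\hbox{for all large }n;\]
\item[ii)] for some neighbourhood $U$ there is $c>0$ such that
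\[\bbP_n\{\O(U,\s)\neq\emptyset\}\leq e^{-cn}\quad\hbox{for all large }n.\]
\end{itemize}
The class of processes satisfying (i) is closed under Cartesian products.}

\vspace{7pt}

Following~\cite{BS}, we call the processes in case (i) \textbf{typical}. In the next two corollaries, $\S=(\s_n)_n$ is any random sequence in which $\s_n$ has law $\bbP_n$.

\vspace{7pt}

\noindent\textbf{Corollary C$_{\mathbf{1}}$.}\quad \emph{Almost surely, for every finite $\X$, the sets $\{P^{\s_n}_\bx:\bx\in\X^V\}$ converge in the Hausdorff metric to the set of typical processes with alphabet $\X$.}

\vspace{7pt}

Thus random covers of a closed surface converge locally-globally, in the sense of Hatami, Lov\'asz and Szegedy~\cite{HLS}. For instance, the independence ratio and the normalized maximum cut and minimum bisection of their Schreier graphs converge to constants. Their Benjamini--Schramm convergence is a theorem of Magee and Puder~\cite{MP}.

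\vspace{7pt}

\noindent\textbf{Corollary C$_{\mathbf{2}}$.}\quad \emph{Almost surely, every $G$-process satisfies $\rmh_\S(\mu)=\rmh^\m_\S(\mu)$. This value is $\hord(\mu)$ if $\mu$ is typical and $-\infty$ otherwise. It is additive under all Cartesian products of processes.}

\vspace{7pt}

Theorems B and C and these corollaries are proved in Section~\ref{sec:apps}.

\subsection{Earlier work and outline}

Over free groups, the growth rate of the \emph{expected} number of good models is Bowen's $f$-invariant~\cite{Bowen10f}, and Shriver proved a relative version~\cite{Shr--rel}. Backhausz, Bordenave and Szegedy~\cite{BBS} and Shriver~\cite{Shr--typ} identified the actual growth rate for processes that satisfy a second moment condition; see~\cite{ABS} for an algebraic example. Random-order formulae for sofic entropy, using the i.i.d.\ order, were proved for Gibbs measures under uniqueness or mixing assumptions in~\cite{Alp,AusPod}.

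Section~\ref{sec:order} uses instead the order given by a Gaussian random walk indexed by the tree. The reason this order is optimal is related to threshold saturation for spatially coupled codes~\cite{KRU,GMU}. The upper bound in Section~\ref{sec:upper} uses the pinning method of~\cite{Mon,RT,CKPZ}.

The main difficulty is the lower bound in Section~\ref{sec:lower}. It must hold inside an arbitrary set of actions of density $e^{-Kn}$, where concentration of measure gives no information. We imitate a random member of that set in boundedly many rounds, and after each round we use the equality case of the upper bound to recover the independence needed for the next.

Section~\ref{sec:surface} cuts a cover of a surface into an action of a free group. Spanning forests in surface groups are familiar from orbit equivalence~\cite{CGMT}, and sofic approximations have been counted with errors $n^{o(n)}$ in~\cite{DKP}. Here the error must be $e^{O(n)}$ for Theorem A and $e^{o(n)}$ for Theorem C.

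\subsection{Next steps}

We do not treat infinite alphabets, or sofic approximations such as chains of normal subgroups, which may lie in the exceptional sets. It would also be interesting to know whether $c$ can be taken arbitrarily large in Theorem C(i).

\section{Background and notation}\label{sec:defs}

Asymptotic notation refers to $n\to\infty$, possibly along a subsequence, and we usually omit the index $n$. We write $\rmD$ for relative entropy, $\rmI$ for mutual information, and $\|\cdot\|$ for total variation distance.

The distance between two actions is the number of pairs $(v,s)$, with $s$ a generator, for which they disagree about $vs$. For every neighbourhood $U$ of a process there are a neighbourhood $U_1$ and $\theta>0$ such that
\begin{equation}\label{eq:robust}
\O(U_1,\s')\subseteq\O(U,\s)\quad\hbox{whenever }\mathrm{dist}(\s,\s')\leq\theta n.
\end{equation}

We use four standard facts.

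\emph{Fano's inequality.} Suppose that $Y$ takes at most $L$ values, and that $A$ is an $\sF$-measurable random set with $|A|\leq L^{1-c}$. Then
\[\bbP(Y\in A)\leq\frac{\log L-\rmH(Y\,|\,\sF)+\log2}{c\log L}.\]

\emph{Marton's inequality}~\cite{Mar}. If $P$ is a product measure with $k$ coordinates, then any $Q$ can be coupled to $P$ with at most $\sqrt{k\,\rmD(Q\|P)/2}$ disagreements in expectation.

\emph{Concentration for permutations}~\cite{Mau}. Given $r$ and $\theta>0$, there is $\eps>0$ such that the following holds for large $n$. In a product of symmetric groups on $rn$ points in total, any two sets of density at least $e^{-\eps n}$ have members that disagree at no more than $\theta n$ points.

\emph{Cycles.} The number $C$ of cycles of a uniform permutation of $V$ satisfies $\bbE q^C=\binom{n+q-1}{n}$. Taking $q=\lceil n/\log n\rceil$ gives
\begin{equation}\label{eq:cycles}
\bbP(C\geq k)\leq\exp\big(-(1-o(1))k\log n+o(n)\big).
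\end{equation}

Now let $F$ be a free group with basis $S$, where $|S|=r$. Let $B_R$ be the ball of radius $R\geq1$ about $e$, and let $O_s=O_s^R:=B_R\cap sB_R$.

Give each vertex $v$ one \textbf{tail} and one \textbf{head} for each $s\in S$. An action of $F$ is then a matching of the $N:=rn$ tails to the heads: the $s$-tail of $v$ is joined by an edge to the $s$-head of $vs$. We write $\s(i)$ for the head matched to the tail $i$. A random action $\s$ is \textbf{diffuse} if
\[\rmH(\s)=(1-o(1))N\log n.\]

An \textbf{$R$-labelling} is an element $\bz$ of $(\X^{B_R})^V$. It gives the $s$-tail of $v$ the \textbf{colour} $(s,(z_v(g))_{g\in O_s})$, and the $s$-head of $v$ the colour $(s,(z_v(s^{-1}g))_{g\in O_s})$. An edge is \textbf{consistent} if its two ends have the same colour. The restrictions to $B_R$ of the names of any $\bx$, called its \textbf{$R$-names}, form a labelling for which all edges are consistent. Conversely, put $x_v:=z_v(e)$. If all edges within distance $R$ of $v$ are consistent, then $z_v$ is the $R$-name of $\bx$ at $v$, by induction on word length.

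\section{Entropy along a random order}\label{sec:order}

The application to surfaces needs a relative version of Theorem A for free groups. So in this section and the next two we fix an $F$-process $(x,y)$ with alphabet $\X\times\Y$ and law $\lambda$. The letter $\sW$ denotes an invariant $\s$-algebra, in some measure-preserving extension of this process, with respect to which $y$ is measurable. Let
\[f_R(x\,|\,\sW):=\rmH(x_{B_R}\,|\,\sW)-\sum_{s\in S}\rmH(x_{O_s}\,|\,\sW).\]

\begin{lem}\label{lem:any-order}
Let $\prec$ be a random total order on $F$ that is jointly invariant with the extension and conditionally independent of $x$ given $\sW$. Then
\[f_R(x\,|\,\sW)\leq\rmH\big(x_e\,\big|\,\sW,\prec,(x_g)_{g\in B_R,\,g\prec e}\big).\]
\end{lem}

\begin{proof}
For finite $D\subset F$, let $\phi(D):=\rmH(x_e\,|\,\sW,\prec,(x_g)_{g\in D,\,g\prec e})$. This decreases as $D$ grows. The chain rule in the order $\prec$ and invariance give $\rmH(x_D\,|\,\sW)=\sum_{g\in D}\phi(g^{-1}D)$. Therefore
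\[f_R(x\,|\,\sW)=\sum_{g\in B_R}\phi(gB_R)-\sum_{\{g,g'\}}\phi(gB_R\cap g'B_R),\]
where the second sum is over the edges of the tree $B_R$. Pair each edge with its endpoint further from $e$. Each pair contributes at most zero, and the remaining term is $\phi(B_R)$.
\end{proof}

Let $\xi=(\xi_{g,s})_{g\in F,s\in S}$ be independent standard Gaussians, independent of the extension. Define heights by $\beta_e=0$ and $\beta_{gs}=\beta_g+\xi_{g,s}$. Comparing heights gives an invariant random order. Let
\[\rmh(x\,|\,\sW):=\rmH(x_e\,|\,\sW,\xi,x_{\{\beta<0\}})\quad\hbox{and}\quad h:=\rmh(x\,|\,y).\]
Let $\sP_t$ be generated by $y$, $\xi$ and $x_{\{\beta<t\}}$, and let $\sP:=\bigcap_{t\in\bbR}\sP_t$ be the remote past. It is invariant, because changing the root only shifts the heights by a $\xi$-measurable constant.

For $D,E\subseteq F$ with $D$ finite, abbreviate $\rmH(x_D\,|\,y,x_E)$ to $\rmH(D|E)$. Reverse martingale convergence gives
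\begin{equation}\label{eq:remote}
\rmH(x_D\,|\,\sP)=\lim_{t\to-\infty}\bbE\,\rmH(D\,|\,\{\beta<t\}).
\end{equation}

\begin{lem}\label{lem:sweep}
For every $R$ we have $f_R(x\,|\,\sP)\geq h$.
\end{lem}

\begin{proof}
Fix $\eps>0$, let $u$ be an independent uniform element of $[0,\eps)$, and let $L_k:=\{\beta<u+k\eps\}$. Define
\[J(D,E):=\bbE\sum_{k\in\bbZ}\Big(\rmH(D\,|\,L_k)-\rmH\big(D\,\big|\,L_k\cup(L_{k+1}\cap E)\big)\Big).\]
The terms are conditional mutual informations, so $J$ increases with $D$. The sum always lies in $[0,|D|\log|\X|]$. Also $J(gD,gE)=J(D,E)$, because $u$ is uniform.

Let $E_1,\dots,E_m$ be the components left after deleting finitely many edges of the tree. We claim that
\begin{equation}\label{eq:split}
\rmH(x_D\,|\,\sP)=\sum_{i=1}^mJ(D,E_i)+O(\eps).
\end{equation}
By~\eqref{eq:remote}, the left side is $\bbE\sum_k(\rmH(D|L_k)-\rmH(D|L_{k+1}))$. Pass from $L_k$ to $L_{k+1}$ by adding the new points of $E_1$, then those of $E_2$, and so on. The total contribution of $E_i$ is the sum that defines $J(D,E_i)$, except that $\beta$ is lowered by $\eps$ on $E_1\cup\dots\cup E_{i-1}$. Up to re-indexing $k$, this shifts boundedly many of the Gaussians by $\pm\eps$. That changes their law by $O(\eps)$ in total variation, which proves~\eqref{eq:split}.

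For $s\in S\cup S^{-1}$, let $T_s$ be the set of reduced words beginning with $s$. By~\eqref{eq:split},
\[\rmH(x_{B_R}\,|\,\sP)=J(B_R,\{e\})+\sum_{s\in S\cup S^{-1}}J(B_R,T_s)+O(\eps).\]
Here $J(B_R,\{e\})\geq h$, since $x_e$ is added when only part of $\{\beta<0\}$ is known. Translation by $s^{-1}$ carries $O_s$ to $O_{s^{-1}}$ and $F\setminus T_s$ to $T_{s^{-1}}$. So~\eqref{eq:split} also gives
\begin{align*}
\rmH(x_{O_s}\,|\,\sP)&=J(O_s,T_s)+J(O_{s^{-1}},T_{s^{-1}})+O(\eps)\\
&\leq J(B_R,T_s)+J(B_R,T_{s^{-1}})+O(\eps).
\end{align*}
Sum over $s\in S$, subtract, and let $\eps\downarrow0$.
\end{proof}

When $y$ is constant, these two lemmas show that the Gaussian order attains the infimum in the definition of order entropy. So in that case $h=\hord(\law(x))$. Since one order is optimal for all processes, $\hord$ is additive over $F$.

\begin{lem}\label{lem:equality}
If $\rmh(x\,|\,\sW)=h$, then $\rmH(x_D\,|\,\sW\vee\sP)=\rmH(x_D\,|\,\sP)$ for every finite $D$.
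\end{lem}

\begin{proof}
By assumption and invariance, almost every $\xi$ satisfies
\[\rmI(x_g;\sW\,|\,y,x_{\{\beta<\beta_g\}})=0\quad\hbox{for all }g.\]
Let $D=\{g_1,\dots,g_m\}$, and normalize the heights to vanish at a point outside $D$. Given the heights off $D$, those on $D$ have an everywhere positive density. We may thus place $g_j$ at height $t$, the points $g_1,\dots,g_{j-1}$ below it, and the rest of $D$ above it. By Fubini's theorem, for almost every $\xi$ and almost every $t$,
\[\rmI\big(x_{g_j};\sW\,\big|\,y,x_{g_1},\dots,x_{g_{j-1}},x_{\{\beta<t\}\setminus D}\big)=0\quad\hbox{for all }j.\]
Summing over $j$ gives $\rmH(x_D\,|\,\sW,x_{\{\beta<t\}})=\rmH(D\,|\,\{\beta<t\})$ for almost every $t<\min_D\beta$. Let $t\to-\infty$ and average over $\xi$. By~\eqref{eq:remote},
\[\rmH(x_D\,|\,\sW\vee\sP)\geq\lim_{t\to-\infty}\rmH(x_D\,|\,\sW\vee\sP_t)=\rmH(x_D\,|\,\sP).\qedhere\]
\end{proof}

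\begin{cor}\label{cor:p}
The random measure $p:=\law(x\,|\,\sP)$ is an equivariant measurable function of $(x,y)$ alone, and $\law(x\,|\,y,p)=p$.
\end{cor}

\begin{proof}
Let $\sP'$ be the remote past for an independent copy $\xi'$ of $\xi$. Lemmas~\ref{lem:any-order} and~\ref{lem:sweep} give $\rmh(x\,|\,\sP')=h$. By Lemma~\ref{lem:equality} and symmetry,
\[\law(x\,|\,\sP)=\law(x\,|\,\sP\vee\sP')=\law(x\,|\,\sP').\]
So $p$ is a function of both $(x,y,\xi)$ and $(x,y,\xi')$, and hence of $(x,y)$. The other assertions hold because $\sP$ is invariant and $(y,p)$ is $\sP$-measurable.
\end{proof}

\section{The upper bound and its equality case}\label{sec:upper}

For $\by\in\Y^V$, let $\O(U,\s,\by):=\{\bx:(\bx,\by)\in\O(U,\s)\}$.

\begin{thm}[Relative version of Theorem A]\label{thm:A+}
Let $\s$ be a uniformly random action of $F$, and let $\eps>0$.
\begin{itemize}
\item[i)] There is a neighbourhood $U$ of $\lambda$ such that, for every $K$ and all large $n$,
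\[\bbP\big\{\exists\by:\ |\O(U,\s,\by)|>e^{(h+\eps)n}\big\}\leq e^{-Kn}.\]
\item[ii)] For every neighbourhood $U$ of $\lambda$ and every $K$, there is a neighbourhood $U'\subseteq U$ such that, for all large $n$,
\[\bbP\big\{\exists\by:\ \O(U',\s,\by)\neq\emptyset\ \hbox{and}\ |\O(U,\s,\by)|<e^{(h-\eps)n}\big\}\leq e^{-Kn}.\]
\end{itemize}
\end{thm}

With $y$ constant, this gives Theorem A for free groups. This section proves part (i), and also describes the models that come close to that bound. The description uses the following terms.

Let $\bz$ be a random $R$-labelling and $\sO$ another random variable. A tuple $(v_1,\dots,v_k)$ is \textbf{dependent} if $\law(z_{v_1},\dots,z_{v_k}\,|\,\sO)$ is at distance more than $1/\log n$ from the product of its marginals. The set of dependent tuples is a function of $\sO$.

Suppose that deterministic measures $p_v\in\Prob(\X^F)$ are given for $v\in V$. Let $p_v^R$ be the marginal on $B_R$. For a tail or head $i$ at $v$, let $p_i$ be the law of its colour when $z_v$ has law $p^R_v$.

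\begin{dfn}\label{dfn:viable}
A random partial matching $\k$ of tails to heads is \textbf{viable} if $\rmH(\k)\geq\bbE|\dom\k|\log n-o(n\log n)$ and the following holds. For every $R$ there are a random $R$-labelling $\bz$ and a random variable $\sO$ that determines $\k$ such that:
\begin{itemize}
\item[V1)] every edge of $\k$ is consistent for $\bz$;
\item[V2)] $\sum_v\bbE\|\law(z_v\,|\,\sO)-p_v^R\|=o(n)$;
\item[V3)] for each $k$, the expected number of dependent $k$-tuples is $O(n^{k-1/3})$;
\item[V4)] $\rmH(\bz\,|\,\k)\geq hn+\bbE\sum_{i\notin\dom\k}\rmH(p_i)-o(n)$, where the sum is over tails.
\end{itemize}
\end{dfn}

\begin{prop}\label{prop:upper}
Let $\by$ be deterministic. Let $(\s,\bx,E)$ be random, where $\s$ is diffuse, $E$ is a set of tails, and $P^\s_{(\bx,\by)}\to\lambda$ in probability. Then
\[\rmH(\bx\,|\,\s,E)\leq hn+o(n).\]
Suppose in addition that $\rmH(\bx\,|\,\s,E)=hn+o(n)$, and that
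\begin{equation}\label{eq:calib}
\frac1n\sum_v\delta_{(\Pi_v^\s(\bx),\Pi_v^\s(\by),p_v)}\to\law(x,y,p)\quad\hbox{in probability.}
\end{equation}
Then $\k:=\s|_E$ is viable.
\end{prop}

\begin{proof}
\emph{Step 1: pinning.}\quad Choose radii $\rho_n\to\infty$ with $|B_{\rho_n}|\leq\log n$, and independent uniform vertices $v_1,v_2,\dots$. Let $e_\ell$ be the entropy of the $\rho_n$-name of $\bx$ at $v_{\ell+1}$, given $\s$, $E$, these vertices, and the $\rho_n$-names at $v_1,\dots,v_\ell$. Then $e_\ell$ is non-increasing and $e_0=O(\log n)$. After $\ell$ names are revealed, the expected relative entropy of the next $k$ with respect to the product of their marginals is $\sum_{j<k}(e_\ell-e_{\ell+j})$. Its average over $0\leq\ell<\sqrt n$ is $O(n^{-1/2}\log n)$.

Choose $\ell$ uniformly from this range, let $\Theta$ record $v_1,\dots,v_\ell$ and their $\rho_n$-names, and let $\sO:=(\s,E,\Theta)$. Then $\rmH(\Theta)=o(n)$. Fix $R$, and let $\bz$ consist of the $R$-names of $\bx$. Property (V1) is clear, and (V3) follows from the inequalities of Pinsker and Markov. Let $q_v:=\law(\Pi^\s_v(\bx)\,|\,\sO)$, and define $q_v^R$ and $q_i$ as for $p_v$.

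\step{Step 2: the information in an edge} Fix $\eta>0$. Round every $q^R_v$ to a point of a finite $\gamma$-net, and call the resulting family $\hat q$. List the tails as $i_1,\dots,i_N$, with those of $E$ first and otherwise in a fixed order. Let $\sF_k$ be generated by $E$, $\Theta$, $\hat q$ and $\s(i_1),\dots,\s(i_{k-1})$. All of these are functions of $\sO$, and $\sF_{N+1}$ determines $\sO$. Since $\rmH(\sF_1)=O(n)$ and $\s$ is diffuse,
\begin{equation}\label{eq:edge-ent}
\sum_k\rmH(\s(i_k)\,|\,\sF_k)\geq N\log n-o(n\log n).
\end{equation}

Call a head $j$ \emph{risky} at time $k$ if, given $\sF_k$, the vertices of $i_k$ and $j$ form a dependent pair with probability more than $1/\log n$. By (V3), the expected number of risky pairs $(k,j)$ is $O(n^{5/3}\log n)$. So on average there are $o(n)$ times with more than $n^{3/4}$ risky heads. By~\eqref{eq:edge-ent} and Fano's inequality, on average there are $o(n)$ times at which $\s(i_k)$ is risky.

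At any other time, put $i=i_k$ and $j=\s(i)$, so that $q_i=q_j$. Under $\law(\bz\,|\,\sF_{k+1})$, the colours of $i$ and $j$ are equal, with law within $2\gamma$ of $q_i$. Under $\law(\bz\,|\,\sF_k)$, the colours of these same two ends have joint law within $4\gamma+o(1)$ of $q_i\times q_i$. The diagonal coupling of $q_i$ has relative entropy $\rmH(q_i)$ with respect to $q_i\times q_i$. By lower semicontinuity and compactness, for small $\gamma$ and large $n$,
\[\rmD\big(\law(\bz\,|\,\sF_{k+1})\,\big\|\,\law(\bz\,|\,\sF_k)\big)\geq\rmH(q_{i_k})-\eta.\]
The left side is always non-negative, and its expectation is $\rmH(\bz\,|\,\sF_k)-\rmH(\bz\,|\,\sF_{k+1})$. Also $\rmH(\bz\,|\,\sF_{N+1})=\rmH(\bx\,|\,\s,E)-o(n)$, and $\rmH(\bz\,|\,\sF_1)\leq\bbE\sum_v\rmH(q_v^R)+\eta n$ for small $\gamma$. Sum first over all $k$, and then over $k>|E|$ only. Since $\eta$ is arbitrary, we obtain
\begin{align}
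\rmH(\bx\,|\,\s,E)&\leq\bbE\sum_v\rmH(q_v^R)-\bbE\sum_{\mathrm{tails}\ i}\rmH(q_i)+o(n),\label{eq:bethe}\\
\rmH(\bz\,|\,\k)&\geq\rmH(\bx\,|\,\s,E)+\bbE\sum_{i\notin E}\rmH(q_i)-o(n).\label{eq:partial}
\end{align}

\step{Step 3: passing to the limit} From any subsequence, extract a further one along which the expected empirical distribution of $(\bx,\by,(q_v)_v)$ converges. Include $(p_v)_v$ as well if it is given. The limit is an invariant process with a compact alphabet. Let $\sW$ be generated by all its components except $x$. At each finite $n$ the names of those components are functions of $\sO$. Testing against continuous functions therefore shows that $q_e=\law(x\,|\,\sW)$ in the limit.

The right side of~\eqref{eq:bethe} is now $nf_R(x\,|\,\sW)+o(n)$. Letting $R\to\infty$ in Lemma~\ref{lem:any-order} gives
\[\limsup\frac1n\rmH(\bx\,|\,\s,E)\leq\rmh(x\,|\,\sW)\leq h.\]
This is the first assertion.

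Under the additional assumptions we get $\rmh(x\,|\,\sW)=h$. Lemma~\ref{lem:equality}, Corollary~\ref{cor:p} and~\eqref{eq:calib} then give
\[\rmH(x_D\,|\,\sW)\geq\rmH(x_D\,|\,\sP)=\rmH(x_D\,|\,y,p_e)\quad\hbox{for all finite }D.\]
Since $(y,p_e)$ is $\sW$-measurable, this forces $q_e=p_e$. That proves (V2), and (V4) follows from~\eqref{eq:partial}. Finally, the bound on $\rmH(\k)$ follows from $\rmH(\s)\leq\rmH(\k)+(N-\bbE|E|)\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A+}(i)]
If this fails, then along a subsequence there are neighbourhoods $U_n$ shrinking to $\lambda$ for which the event has probability $e^{-o(n\log n)}$. This remains true after fixing one $\by$. Choose $\s$ uniformly from the resulting event, and then $\bx$ uniformly from $\O(U_n,\s,\by)$. This contradicts Proposition~\ref{prop:upper} with $E=\emptyset$.
\end{proof}

\section{Obtaining many models from one}\label{sec:lower}

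This section proves Theorem~\ref{thm:A+}(ii). We begin with a lemma about matching colours.

\begin{lem}\label{lem:block}
Given a finite set of colours and $C,\eta>0$, the following holds for large $m$. Let $P$ be a law on $\mathrm{Sym}(m)$ whose relative entropy with respect to the uniform law is at most $Cm$. Let $\mathbf c=(c_1,\dots,c_m,c'_1,\dots,c'_m)$ be independent colours with a common law $\pi$. Then $\mathbf c$ can be coupled with a permutation $\tau$ of law $P$ so that
\[\rmI(\tau;\mathbf c)\leq m\rmH(\pi)\quad\hbox{and}\quad\bbE|\{i:c_i\neq c'_{\tau(i)}\}|\leq\eta m.\]
\end{lem}

\begin{proof}
Choose $\tau$ with law $P$ and, independently, i.i.d.\ colours $d'_1,\dots,d'_m$ with law $\pi$. Let $d_i:=d'_{\tau(i)}$ and $\mathbf d:=(d,d')$. Then $\rmI(\tau;\mathbf d)=\rmH(\mathbf d)-\rmH(d')\leq m\rmH(\pi)$.

Let $\theta_i$ be the largest atom of $\law(\tau(i)\,|\,\tau(1),\dots,\tau(i-1))$. Since $\rmH(\tau)\geq m\log m-(C+1)m$, Fano's inequality gives $\sum_i\bbE\theta_i\leq(C+2)m/\log m$. Given these earlier values of $\tau$ and also $d'$, the law of $d_i$ is a weighted average of the point masses at the $d'_j$. As a function of $d'$, it has mean $\pi$, and each coordinate has variance at most $\theta_i$. Therefore
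\[\rmH(d\,|\,d')\geq\sum_i\rmH\big(d_i\,\big|\,d',\tau(1),\dots,\tau(i-1)\big)\geq m\rmH(\pi)-o(m),\]
uniformly in $P$ and $\pi$. Equivalently, $\rmD(\law(\mathbf d)\|\pi^{\times2m})=o(m)$. By Marton's inequality we can couple $\mathbf c$ to $\mathbf d$ with $o(m)$ expected disagreements. Do this conditionally independently of $\tau$ given $\mathbf d$.
\end{proof}

\subsection{Fixing the names of one model}

Suppose that Theorem~\ref{thm:A+}(ii) fails for some $\eps$, $U$ and $K$. Then $h>\eps$, and along a subsequence there are at least $e^{-Kn}n!^r$ actions $\s$, each with a pair $(\bx^\s,\by^\s)$, such that the empirical distributions of these pairs tend uniformly to $\lambda$ and
\begin{equation}\label{eq:poor}
|\O(U,\s,\by^\s)|<e^{(h-\eps)n}.
\end{equation}
Choose $R_n\to\infty$ so slowly that there are at most $\log n$ possible $R_n$-names, and that the marginals of these empirical distributions on $B_{R_n}$ approach that of $\lambda$ in total variation.

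The $R_n$-names have $e^{o(n)}$ possible frequency vectors $\nu$, and at most $e^{n\rmH(\nu)}$ labellings have a given one. So some labelling $\bw$ is the family of $R_n$-names of $(\bx^\s,\by^\s)$ for at least $n!^re^{-Kn-n\rmH(\nu)-o(n)}$ of these actions. In particular, they share the same $\by$. Let $\s^\ast$ be chosen uniformly among them.

We call the colours given by $\bw$ \textbf{classes}, and reserve the word `colour' for other labellings. Let $\M(\bw)$ be the set of actions that match every tail to a head in its class. Then $\s^\ast\in\M(\bw)$, and $\by$ has the same $R_n$-names over all members of $\M(\bw)$. Let $n_i$ be the number of heads in the class of the tail $i$. Then
\[\sum_i\log n_i=N\log n-n\sum_{s\in S}\rmH(\nu_s),\]
where $\nu_s$ is the marginal of $\nu$ on $O_s^{R_n}$. Empirical distributions are invariant, so Lemma~\ref{lem:any-order} gives $\rmH(\nu)-\sum_s\rmH(\nu_s)\leq\log|\X\times\Y|$. Hence
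\begin{equation}\label{eq:deficit}
\rmH(\s^\ast)\geq\sum_i\log n_i-K'n,\qquad K':=K+r+\log|\X\times\Y|+1.
\end{equation}
It is essential that $K'$ does not grow with $R_n$.

Let $p_v$ be the conditional expectation of $p$ given that $(x,y)$ equals $w_v$ on $B_{R_n}$, chosen arbitrarily if that event is null. Viability now refers to these measures. Corollary~\ref{cor:p} and martingale convergence have two consequences.
\begin{itemize}
\item[P1)] The empirical distribution of $(\Pi^\s_v(\by),p_v)$ tends to $\law(y,p)$, uniformly over $\s\in\M(\bw)$.
\item[P2)] For fixed $R$, there are laws $\pi_i$ on colours, depending only on the class of $i$, such that $\sum_i\|p_i-\pi_i\|=o(n)$. The sum is over all tails and heads.
\end{itemize}
For (P2), take the conditional expectation of the marginal of $p$ on $O^R_s$ given $(x,y)$ on $O_s^{R_n}$. This works for heads as well as tails because $p$ is equivariant.

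The empty matching is viable. Indeed, let the $z_v$ be independent with laws $p^R_v$, and let $\sO$ be constant. Then (V1)--(V3) are clear, and (P1) and Lemma~\ref{lem:sweep} give
\[\rmH(\bz)-\sum_{\mathrm{tails}\ i}\rmH(p_i)=nf_R(x\,|\,\sP)+o(n)\geq hn-o(n).\]

\subsection{Extending a viable matching}

Let $\k$ be a partial matching that respects classes, and let $E$ be a set of tails outside its domain. A family of \textbf{proposals} $\alpha$ assigns to each $i\in E$ a head in its class. A proposal is \textbf{accepted} if its head is neither used by $\k$ nor proposed by another tail. Let $\k+\alpha$ consist of $\k$ and the accepted proposals.

\begin{lem}\label{lem:round}
Suppose that $\k$ is viable and is determined by a random variable $\sH$, and that $E$ is deterministic. For $i\in E$, let $a_i$ be an $\sH$-measurable law on the heads in the class of $i$. Assume that
\[\bbE\sum_{i\in E}(\log n_i-\rmH(a_i))\leq K'n.\]
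Then there are random proposals $\alpha$ such that:
\begin{itemize}
\item[a)] $\bbE\,\rmD\big(\law(\alpha\,|\,\sH)\,\big\|\,\prod_ia_i\big)=o(n)$;
\item[b)] $\k+\alpha$ is viable;
\item[c)] there are a random $\s'\in\M(\bw)$ extending $\k+\alpha$ and a random $\bx$ such that $P^{\s'}_{(\bx,\by)}\to\lambda$ in probability and $\rmH(\bx\,|\,\s')\geq hn-o(n)$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $R$ and $\eta>0$. Let $K'':=K'+2r\log2$, and take $m$ from Lemma~\ref{lem:block} with $C=K''/\eta$. Adjoin the pair $(\bz,\sO)$ of Definition~\ref{dfn:viable}, conditionally independently of $\sH$ given $\k$. Call the tails outside $\dom\k$ \emph{free}, and let $N'$ be their number.

\step{Step 1: a reference experiment} Given $\sH$, and independently of $(\bz,\sO)$, draw proposals $\alpha^\circ$ from $\prod_ia_i$. Complete $\k+\alpha^\circ$ uniformly at random to $\s^\circ\in\M(\bw)$. If every $a_i$ were uniform, then by symmetry $\s^\circ$ would be a uniform completion of $\k$. So the expected relative entropy of $\law(\s^\circ\,|\,\sH)$ with respect to a uniform completion is at most $K'n$. As there are $O(\log n)$ classes,
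\begin{equation}\label{eq:ref-ent}
\rmH(\s^\circ\,|\,\sH)\geq\bbE N'\log n-o(n\log n).
\end{equation}

Reveal the set $E'$ of accepted tails and the set $Q$ of heads that received rejected proposals. This raises the expected relative entropy to at most $K''n$. Given this information, the rejected proposals are independent of $\s^\circ$, and the probability of each completion is proportional to
\begin{equation}\label{eq:product-form}
\prod_{i\in E'}a_i(\s^\circ(i))\,1_{\{\s^\circ(i)\notin Q\}}.
\end{equation}

In each class, order the free tails independently at random and cut them into \emph{blocks} of size $m$. This leaves $o(n)$ tails over. Let $\sA$ consist of $\sH$, $E'$, the rejected proposals, the blocks, the \emph{set} $\s^\circ(I)$ for each block $I$, and the values of $\s^\circ$ on the leftover tails. By~\eqref{eq:product-form}, the bijections $\s^\circ|_I$ are conditionally independent given $\sA$. Call their conditional laws $P_I$. By the chain rule,
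\begin{equation}\label{eq:block-ent}
\bbE\sum_I\rmD(P_I\,\|\,\mathrm{uniform})\leq K''n.
\end{equation}

\step{Step 2: the colours in a block} Each block gives a $2m$-tuple of vertices: those of its tails, in order, and those of their images under $\s^\circ$. Consider the entropies of these tuples given $(\sH,\sO)$. Their tails contribute $\bbE N'\log n-o(n\log n)$ in total. So do their heads, by~\eqref{eq:ref-ent} and Han's inequality, which says that a random set of $m$ coordinates out of $k$ carries at least $m/k$ of the joint entropy. We apply that inequality within each class.

By (V3), with high probability there are at most $n^{2m-1/4}$ dependent $2m$-tuples. So Fano's inequality shows that on average only $o(n)$ blocks give dependent tuples. Let $\mathbf c_I$ be the colours that $\bz$ gives to $I\cup\s^\circ(I)$, and let $\pi_I$ be the law that (P2) assigns to the class of $I$. The law of $\bz$ given $(\sA,\sO)$ is its law given $\sO$. Using (V2) and (P2), and then averaging over $\sO$, we conclude that
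\begin{equation}\label{eq:block-iid}
\bbE\sum_I\big\|\law(\mathbf c_I\,|\,\sA)-\pi_I^{\times2m}\big\|=o(n).
\end{equation}

\step{Step 3: rematching the blocks} Form $\s'$ by choosing new bijections $I\to\s^\circ(I)$, independently given $(\sA,\bz)$, as follows. If $\rmD(P_I\|\mathrm{uniform})>Cm$, use the law $P_I$. Otherwise, with probability
\[\min\Big\{1,\frac{\pi_I^{\times2m}(\mathbf c_I)}{\law(\mathbf c_I\,|\,\sA)(\mathbf c_I)}\Big\}\]
use the conditional law of $\tau$ given $\mathbf c=\mathbf c_I$ from Lemma~\ref{lem:block}, and with the remaining probability use $P_I$.

By (V1),~\eqref{eq:block-ent} and~\eqref{eq:block-iid}, the expected number of edges of $\s'$ that are inconsistent for $\bz$ is at most $(r+1)\eta n+o(n)$. Put $x_v:=z_v(e)$. Then $z_v$ is the $R$-name of $\bx$ over $\s'$ at all but $O_R(\eta)n+o(n)$ vertices, in expectation.

Let $\Delta:=\bbE\,\rmD(\law(\s'\,|\,\sA)\,\|\,\law(\s^\circ\,|\,\sA))$. Convexity of relative entropy, Lemma~\ref{lem:block} and (P2) give
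\begin{align*}
\rmI(\bz;\s'\,|\,\sA)+\Delta&=\bbE\,\rmD\big(\law(\s'\,|\,\sA,\bz)\,\big\|\,\law(\s^\circ\,|\,\sA)\big)\\
&\leq\bbE\sum_Im\rmH(\pi_I)\leq\bbE\sum_{i\notin\dom\k}\rmH(p_i)+o(n).
\end{align*}
Since $\rmH(\bz\,|\,\sA)=\rmH(\bz\,|\,\k)$, property (V4) turns this into
\begin{equation}\label{eq:key}
\rmH(\bz\,|\,\s',\sA)\geq hn+\Delta-o(n).
\end{equation}

\step{Step 4: conclusion} Now let $R\to\infty$ and $\eta\to0$, with $\eta$ small enough in terms of $R$, and so slowly that all the error terms above remain negligible. Then $\rmH(\bz\,|\,\bx,\s')=o(n)$, so~\eqref{eq:key} holds with $\bx$ in place of $\bz$.

By (V2), (V3) with $k=2$, and Chebyshev's inequality, empirical averages of $\bz$ behave as if the $z_v$ were drawn independently from the $p_v^R$. With (P1) and Corollary~\ref{cor:p}, this gives~\eqref{eq:calib} for $(\s',\bx)$.

The action $\s'$ is diffuse. Indeed, $\s'$ and $\s^\circ$ differ only within blocks, so $\rmH(\s'\,|\,\k)\geq\rmH(\s^\circ\,|\,\k)-N\log m$. Also $\rmH(\s')\geq\rmH(\k)+\rmH(\s'\,|\,\k)-N\log2$. Now use~\eqref{eq:ref-ent} and the viability of $\k$.

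We may therefore apply Proposition~\ref{prop:upper} to $\s'$, $\bx$ and the $\sA$-measurable set $E'\cup\dom\k$. Its upper bound and~\eqref{eq:key} force $\Delta=o(n)$, and they show that its equality case applies.

Finally, recover $\alpha$ from $(\sA,\s')$ by the rule that recovers $\alpha^\circ$ from $(\sA,\s^\circ)$: keep the rejected proposals, and use $\s'$ on $E'$. Since $\Delta$ is finite, the accepted tails are still those of $E'$. Conclusion (a) follows from $\Delta=o(n)$, and (b) from the equality case. We have already proved (c).
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:A+}(ii)]
\emph{Step 1.}\quad Fix a large integer $J$. Order the tails at random as $i_1,\dots,i_N$. Let $e_k$ be the entropy of $\s^\ast(i_k)$ given the order and $\s^\ast(i_1),\dots,\s^\ast(i_{k-1})$. By symmetry $e_k$ is non-increasing, and~\eqref{eq:deficit} gives $\sum_k(e_1-e_k)\leq K'n$.

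Let $\ell:=\lfloor N/J^2\rfloor$ and $T:=J^2-J$, and let $E_1,\dots,E_T$ be the first $T$ consecutive batches of $\ell$ tails. At least $N/J$ tails remain, so $e_1-e_{T\ell+1}\leq K'nJ/N$. Let $\s^\ast_{<j}$ be the restriction of $\s^\ast$ to the batches before $E_j$. For $i\in E_j$, let $a_i:=\law(\s^\ast(i)\,|\,\s^\ast_{<j})$, and let
\[t_j:=\bbE\,\rmD\Big(\law(\s^\ast|_{E_j}\,|\,\s^\ast_{<j})\,\Big\|\,\prod_{i\in E_j}a_i\Big).\]
The average of $t_j$ over the order is at most $\ell(e_{(j-1)\ell+1}-e_{j\ell+1})$. So we can fix an order for which $\sum_jt_j\leq K'n/J$. By~\eqref{eq:deficit} and the chain rule, each batch satisfies the entropy assumption of Lemma~\ref{lem:round}.

\step{Step 2} Start with $\k_0=\emptyset$, and generate $\s^\ast$ one batch at a time. In round $j$, let $\sH$ consist of $\s^\ast_{<j}$ and all earlier proposals. Lemma~\ref{lem:round} gives a conditional law for proposals $\alpha_j$ on $E_j$ such that $\k_j:=\k_{j-1}+\alpha_j$ is viable. Given $\sH$, couple this law with $\law(\s^\ast|_{E_j}\,|\,\s^\ast_{<j})$, by applying Marton's inequality to each of them and $\prod_ia_i$. The expected number of disagreements is at most $\sqrt{\ell t_j/2}+o(n)$. After round $T$, generate the rest of $\s^\ast$ from its conditional law.

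Call a proposal \emph{wrong} if it disagrees with $\s^\ast$. By the Cauchy--Schwarz inequality, the expected number of wrong proposals is at most $n\sqrt{rK'/J}+o(n)$. A correct proposal can be rejected only because its head also received a wrong one, in the same or an earlier round. Each wrong proposal accounts for at most one such rejection.

Adjoin the pair $(\s',\bx)$ given by Lemma~\ref{lem:round}(c) in the last round. Since $\s'$ extends $\k_T$,
\begin{equation}\label{eq:close}
\bbE\,\mathrm{dist}(\s',\s^\ast)\leq\big(r/J+2\sqrt{rK'/J}\big)n+o(n).
\end{equation}

\step{Step 3} Take $U_1$ and $\theta$ from~\eqref{eq:robust}. We have $\bx\in\O(U_1,\s',\by)$ with high probability, and $\rmH(\bx\,|\,\s')\geq hn-o(n)$. Hence
\[\bbP\big\{|\O(U_1,\s',\by)|\geq e^{(h-\eps)n}\big\}\geq\eps/\log|\X|-o(1).\]
If $J$ was chosen large enough, then by~\eqref{eq:close} this event meets the event $\mathrm{dist}(\s',\s^\ast)\leq\theta n$. On the intersection we have $|\O(U,\s^\ast,\by)|\geq e^{(h-\eps)n}$, contrary to~\eqref{eq:poor}.
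\end{proof}

\section{Surface groups}\label{sec:surface}

Now let
\[G=\langle a_1,b_1,\dots,a_d,b_d\ |\ [a_1,b_1]\cdots[a_d,b_d]\rangle,\qquad d\geq2,\]
where $[a,b]=a^{-1}b^{-1}ab$. Write $a=a_1$ and $b=b_1$, let $S'$ be the set of the other generators, and let $c:=([a_2,b_2]\cdots[a_d,b_d])^{-1}$. The relation becomes
\begin{equation}\label{eq:relation}
ab=bac.
\end{equation}
Let $F$ be the free group with basis $\{a,t\}\cup S'$. It maps onto $G$ by $t\mapsto b$.

By the formula of Frobenius (see~\cite{LS}), a permutation $\tau$ of $V$ is a product of $k$ commutators in $n!^{2k-1}\sum_\chi\chi(\tau)/\chi(1)^{2k-1}$ ways. The sum is over the $e^{o(n)}$ irreducible characters. Taking $k=d$ and then $k=d-1$, we see that $G$ has at least $n!^{2d-1}$ actions on $V$, and that under $\bbP_n$
\begin{equation}\label{eq:frob}
\law(\s(a_i),\s(b_i))\leq e^{o(n)}\cdot\mathrm{uniform}\quad\hbox{for each }i.
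\end{equation}

\subsection{Cutting a cover}

Fix $\delta\in(0,1)$ and let $M:=\lceil\log^2n\rceil$. Given an action $\s$ of $G$, cut each $b$-cycle longer than $2M$ into \textbf{segments} with lengths in $[M,2M]$. Each shorter cycle counts as one segment. Mark the segments independently with probability $\delta$, and let $D$ be the union of the marked ones. Then $|D\triangle Db^{-1}|\leq n/M$.

Define a random action $\t\s$ of $F$ as follows. The generators in $S'$ act as in $\s$. The generator $a$ acts as in $\s$ outside $D$, and $t$ acts as $b$ on $D\cap Db^{-1}$. Complete these two partial permutations independently and uniformly at random.

\begin{lem}\label{lem:encode}
Let $K>0$, and let $\cG$ be any set of actions in which $a$ and $b$ each have at most $2Kn/\log n$ cycles. If $\s$ has law $\bbP_n$, then every $\rho$ and $D'$ satisfy
\[\bbP\{\s\in\cG,\ \t\s=\rho,\ D=D'\}\leq e^{4Kn+o(n)}\binom{n}{|D'|}\,n!^{-2d}.\]
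\end{lem}

\begin{proof}
Given $(\s,D)$, each value of $\t\s$ has probability at most $1/(|D|!\,(n-|D|)!)$. So it suffices to show that at most $e^{4Kn+o(n)}$ members of $\cG$ are compatible with a given $(\t\s,D)$.

That pair determines $c$, and it determines $a$ outside $D$. Specify the set $D\triangle Db^{-1}$ and the values of $b$ on it, in $n^{O(n/M)}=e^{o(n)}$ ways. Then $b$ is known on $D\cup Db^{-1}$. Specify $b$ also at one point of each $a$-cycle that misses $D$, in at most $e^{2Kn}$ ways.

If $v\notin D\cup Db^{-1}$, then by~\eqref{eq:relation} the point $vb$ is the unique $v'\notin D$ with $v'ac=(va)b$. Working backwards along the $a$-cycles, we recover all of $b$. Finally $(vb)a=(va)bc^{-1}$, so $a$ is determined by one value on each $b$-cycle. There are at most $e^{2Kn}$ choices for these.
\end{proof}

We must also check that nearby vertices are marked independently unless they are joined by a short power of $b$. Call $v$ a \textbf{$g$-return} if $vg=vb^j$ for some $|j|\leq2M$. We first treat free groups.

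\begin{lem}\label{lem:free-returns}
Consider a diffuse random action of a free group that has $b$ in its basis. Then $b$ has $o(n)$ cycles in expectation, and every $g\notin\langle b\rangle$ has $o(n)$ returns in expectation.
\end{lem}

\begin{proof}
The first claim follows from~\eqref{eq:cycles} and Fano's inequality. For the second, use induction on the length of the reduced word $g$. Write $g=g_1s^{\pm1}g_2$ with $s\neq b$. If the path spelled by $g$ from $v$ uses the edge for this letter twice, then a nonempty proper subword of $g$ fixes a vertex of the path. By induction and the first claim, this happens for $o(n)$ vertices.

Hide the edges not labelled $b$ independently with probability $1/2$, and reveal all the others. For each remaining $g$-return, with probability at least $2^{-|g|}$ the chosen edge is the only hidden edge of its path. If the tail of that edge is at $v'$, then its head is at $v'g_1^{-1}b^jg_2^{-1}$ or $v'g_2b^{-j}g_1$, according to the sign, for some $|j|\leq2M$. So the head belongs to a list of $O(M)$ candidates computed from the revealed edges. By diffuseness, the conditional entropies of the hidden edges fall short of $\log n$ by $o(n\log n)$ in total. By Fano's inequality, only $o(n)$ of them belong to their lists on average.
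\end{proof}

\begin{lem}\label{lem:regular}
For every $K>0$ there are sets $\cG_K$ of actions of $G$, with $\bbP_n(\cG_K)\geq1-e^{-Kn}$ for large $n$, that have the following properties. Every generator has at most $2Kn/\log n$ cycles, and every $g\notin\langle b\rangle$ has $o(n)$ returns, uniformly over $\cG_K$.
\end{lem}

\begin{proof}
By~\eqref{eq:cycles} and~\eqref{eq:frob}, the condition on cycles fails with probability at most $e^{-2Kn+o(n)}$. Fix $g\notin\langle b\rangle$ and $\eps>0$, and consider the actions that satisfy this condition but have at least $\eps n$ $g$-returns. By a diagonal argument, it suffices to show that they have probability less than $e^{-2Kn}$ for large $n$. Suppose not, and choose $\s$ uniformly among them.

Cut $\s$ using the \emph{second} handle $(a_2,b_2)$ in place of $(a,b)$. This is possible because the presentation is cyclically symmetric. Let $c_2$ be the corresponding word, so that $a_2b_2=b_2a_2c_2$. By Lemma~\ref{lem:encode}, the resulting action $\t\s$ is diffuse. Now $b$ is a basis element, and it acts in $\t\s$ exactly as in $\s$.

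The generator $a_2$ acts in the same way in $\s$ and $\t\s$ except at $\delta n$ points on average. If $j\geq0$ is least with $va_2^j\in D$, then $vb_2$ is the image of $v$ under $a_2^jt(a_2c_2)^{-j}$ in $\t\s$, unless one of $v,\dots,va_2^j$ lies in $D\triangle Db_2^{-1}$. By~\eqref{eq:frob}, Lemma~\ref{lem:free-returns} applies to the pair $(\s(a_2),\s(b_2))$. It shows that $v,va_2,\dots,va_2^{L-1}$ lie in distinct segments for all but $o(n)$ vertices. So $j<L$ except at $(1-\delta)^Ln+o(n)$ vertices on average.

Choose $\delta$ small and then $L$ large, and apply these substitutions to a word for $g$. Outside $\eps n/2$ vertices on average, $vg$ is the image of $v$ in $\t\s$ under one of finitely many words that map to $g$. None of those words lies in $\langle b\rangle$. This contradicts Lemma~\ref{lem:free-returns}.
\end{proof}

\subsection{The associated process over the free group}

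Let $x$ be a $G$-process with law $\mu$. Independently of $x$, mark each coset $g\langle b\rangle$ with probability $\delta$, and let $y$ be the indicator of the marked points. The pair $(x,y)$ is a random point of a probability space on which $G$ acts.

Associate to each basis element of $F$ a partial measure-preserving transformation of that space. For $s\in S'$, move the root to $s$. For $a$, move the root to $a$, provided $y_e=0$. For $t$, move the root to $b$, provided $y_e=1$. Extend each of these to a measure-preserving Markov kernel: from a point outside the domain, jump to an independent point conditioned to lie outside the range. Run the stationary Markov chain indexed by $F$ with these kernels, and record the pair $(x_e,y_e)$ of each state. Let $\lambda_\delta$ be the law of the resulting $F$-process, and let $h_\delta(\mu)$ be its relative entropy $\rmh(x\,|\,y)$ from Section~\ref{sec:order}.

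In the Cayley graph of $G$ or of $F$, call an edge \textbf{real} if it is labelled by $S'$, or is an $a$-edge leaving an unmarked point, or is a $b$- or $t$-edge leaving a marked point.

\begin{lem}\label{lem:forest}
The real edges of $G$ form a forest. For each finite $W\subset G$, the tree $T$ of $e$ contains $W$ with probability $1-O_W(\delta)$.
\end{lem}

\begin{proof}
By~\eqref{eq:relation}, $G$ is an HNN extension of the free group on $\{a\}\cup S'$ with stable letter $b$. By Britton's lemma, a nonempty reduced closed path contains a subpath $b^{-1}a^kb$ or $b(ac)^kb^{-1}$ with $k\neq0$. If its two $b$-edges are real, then both ends of its middle part are marked. But one of those ends is the start of an $a$-edge of the path, and that edge is not real.

The ends of a $b$-edge at $g$ are joined by the real path $a^jb(ac)^{-j}$, where $j\geq0$ is least such that $ga^j$ is marked. Such a $j$ exists almost surely. So the ends of any edge lie in the same tree with probability at least $1-\delta$.
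\end{proof}

\begin{lem}\label{lem:hdelta}
We have $h_\delta(\mu)\geq\hord(\mu)$, and $h_\delta(\mu)\to\hord(\mu)$ as $\delta\downarrow0$. Both $h_\delta$ and $\hord$ are additive under Cartesian products.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:forest}, the real component of $e$ in $F$ maps bijectively onto $T$. Given $y$, it carries a sample of $x_T$, and the other components carry independent samples. So
\[h_\delta(\mu)=\bbE\,\rmH(x_e\,|\,x_{T\cap\{\beta<0\}}),\]
where $\beta$ is the Gaussian walk indexed by $T$. This is additive in $\mu$. Order the trees of $G$ by independent uniform labels, and order each tree by its Gaussian walk. The past of $e$ in this invariant order contains $T\cap\{\beta<0\}$, so $\hord(\mu)\leq h_\delta(\mu)$.

Conversely, let $\prec$ be any invariant random order on $G$, independent of $x$ and $y$. Include it in the state of the Markov chain. It orders each real component of $F$, and we order the components by independent labels. Lemmas~\ref{lem:any-order} and~\ref{lem:sweep}, with $\sW=\sP$ and $R\to\infty$, give
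\[h_\delta(\mu)\leq\bbE\,\rmH\big(x_e\,\big|\,(x_g)_{g\in T,\,g\prec e}\big)\leq\bbE\,\rmH\big(x_e\,\big|\,(x_g)_{g\in W,\,g\prec e}\big)+O_W(\delta).\]
Let $\delta\downarrow0$, then let $W\uparrow G$, and take the infimum over $\prec$.
\end{proof}

\begin{lem}\label{lem:transfer}
The following hold for all large $n$.
\begin{itemize}
\item[a)] Given $\delta$, $K$ and a neighbourhood $\t U$ of $\lambda_\delta$, there is a neighbourhood $U$ of $\mu$ such that $\bbP\{\bx\in\O(\t U,\t\s,1_D)\}\geq3/4$ for all $\s\in\cG_K$ and $\bx\in\O(U,\s)$.
\item[b)] Given a neighbourhood $U$ of $\mu$, for all small $\delta$ there is a neighbourhood $\t U$ of $\lambda_\delta$ such that $\O(\t U,\t\s,1_D)\subseteq\O(U,\s)$ for all $\s$, $D$ and $\t\s$ as above.
\end{itemize}
\end{lem}

\begin{proof}
(a) It suffices to consider sequences with $\s\in\cG_K$ and $P^\s_\bx\to\mu$. Fix $g,g'\in G$. By Lemma~\ref{lem:regular}, for all but $o(n)$ vertices $v$, the points $vg$ and $vg'$ share a segment exactly when $g\langle b\rangle=g'\langle b\rangle$. Each segment affects $O(M)$ names of a given radius. So Chebyshev's inequality gives $P^\s_{(\bx,1_D)}\to\law(x,y)$ in probability.

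Now explore $\t\s$ to a fixed depth from a uniform vertex. With high probability, each real edge acts as in $\s$, and each other edge leads to an almost uniform point of the appropriate set. In the limit this is the Markov chain that defines $\lambda_\delta$. Explorations from two independent vertices are asymptotically independent, so $P^{\t\s}_{(\bx,1_D)}\to\lambda_\delta$ in probability.

(b) We may assume that $U$ is a ball defined by the marginals on a finite set $W$. Choose $R$ so that, with $\lambda_\delta$-probability $1-O_W(\delta)$, every $g\in W$ is the image of a real path from $e$ of length at most $R$. The real edges of $\t\s$ act as in $\s$, with at most $n/M$ exceptions. So, at all but $o(n)$ of the vertices where such paths exist, the name of $\bx$ on $W$ over $\s$ is a fixed function of the $R$-name of $(\bx,1_D)$ over $\t\s$. Under $\lambda_\delta$, that function returns $x_W$. The claim follows if $\delta$ and then $\t U$ are small enough.
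\end{proof}

\begin{proof}[Proof of Theorem A for surface groups]
Additivity is part of Lemma~\ref{lem:hdelta}. We may restrict attention to $\cG_{K+1}$. There, by Lemma~\ref{lem:encode}, the law of $\t\s$ is at most $e^{O(n)}$ times the uniform law. So if we apply Theorem~\ref{thm:A+} to $\lambda_\delta$ with a large enough constant, then $\t\s$ lies in either of its exceptional events with probability at most $e^{-(K+1)n}$.

For part (i), choose $\delta$ with $h_\delta(\mu)<\hord(\mu)+\eps/3$. Take $\t U$ from Theorem~\ref{thm:A+}(i) with $\eps/3$, and then $U\subseteq U_0$ from Lemma~\ref{lem:transfer}(a). With conditional probability at least $1/2$, at least half of $\O(U,\s)$ lies in $\O(\t U,\t\s,1_D)$. If $\s$ violates (i), this makes $\t\s$ exceptional.

For part (ii), apply Lemma~\ref{lem:transfer}(b) to this $U$ to obtain new choices of $\delta$ and $\t U$. Take $\t U'$ from Theorem~\ref{thm:A+}(ii), and then $U'\subseteq U$ from Lemma~\ref{lem:transfer}(a). Suppose that $\s$ violates (ii). Then $\O(\t U',\t\s,1_D)$ is nonempty with conditional probability at least $3/4$, while
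\[|\O(\t U,\t\s,1_D)|\leq|\O(U,\s)|<e^{(h_\delta(\mu)-\eps)n}.\]
Again this makes $\t\s$ exceptional. So the two violations have total probability $O(e^{-(K+1)n})$.
\end{proof}

\section{Applications to sofic entropy and random covers}\label{sec:apps}

We use the following theorem of Austin~\cite[Section 8]{Aus--add}: for any sofic approximation and any process with a finite alphabet,
\begin{equation}\label{eq:ps}
\rmh^\m_\S(\mu)=\lim_{k\to\infty}\frac1k\rmh_\S(\mu^{\times k}).
\end{equation}

\begin{proof}[Proof of Theorem B]
Suppose that the law of $\s_n$ is at most $e^{Kn}\bbP_n$. By the Borel--Cantelli lemma, $\s_n$ eventually avoids any given sequence of events of $\bbP_n$-probability at most $e^{-(K+1)n}$. For surface groups, Lemma~\ref{lem:regular} now shows that $\S$ is a sofic approximation. For free groups we use Lemma~\ref{lem:free-returns}, noting that a uniform member of any set of probability $e^{-O(n)}$ is diffuse.

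Fix a countable base for each space $\Prob(\X^G)$. Consider all bounds of the two forms in Theorem A, with basic open sets and rational exponents, that fail with $\bbP_n$-probability at most $e^{-(K+1)n}$ for large $n$. There are countably many, so almost surely each of them holds for $\s_n$ eventually. By Theorem A, these bounds imply $\rmh_\S(\mu)\leq\hord(\mu)$ for every $\mu$. If $\rmh_\S(\mu)\neq-\infty$, then every $\O(U',\s_n)$ is nonempty infinitely often, so they also imply the reverse inequality. The same reasoning applies to any subsequence. The remaining assertions follow from~\eqref{eq:ps} and the additivity of $\hord$.
\end{proof}

Theorem C needs two counting lemmas. The first is the first moment calculation of~\cite{Bowen10f,Shr--rel}. Let $(x,y)$ be an $F$-process with law $\lambda$, and let $f:=\inf_Rf_R(x\,|\,y)$. For a radius $R'$, the pairs $(\rho,\by)$ of an action and a configuration are partitioned according to the family $\bw$ of $R'$-names of $\by$. Each cell has the form $\M(\bw)\times\{\by\}$, where $\M(\bw)$ is defined as in Section~\ref{sec:lower} and is a coset of a product of symmetric groups. Let $Z(U,\bw)$ be the average of $|\O(U,\rho,\by)|$ over this cell.

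\begin{lem}\label{lem:first-moment}
Let $\eps>0$. The following hold for all large $n$.
\begin{itemize}
\item[a)] For every large $R'$ there is a neighbourhood $U$ of $\lambda$ such that $Z(U,\bw)\leq e^{(f+\eps)n}$ for all $\bw$.
\item[b)] For every neighbourhood $U$ and every large $R'$, we have $Z(U,\bw)\geq e^{(f-\eps)n}$ if the frequencies of $\bw$ are close enough to the law of $y_{B_{R'}}$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $R\leq R'$, and consider the $R$-labellings $\bz$ whose joint frequencies with $\bw$ are close to the law of $(x_{B_R},y_{B_{R'}})$. Up to arbitrarily small errors in the exponents, Stirling's formula gives the following. There are $\exp(n\rmH(x_{B_R}\,|\,y_{B_{R'}}))$ such labellings. If each class has equally many tails and heads of each colour, then the proportion of $\M(\bw)$ for which all edges are consistent is
\[\exp\Big(-n\sum_s\rmH\big(x_{O^R_s}\,\big|\,y_{O_s^{R'}}\big)\Big).\]
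The exponential rate of the product tends to $f_R(x\,|\,y)$ as $R'\to\infty$.

For (a), choose $R$ with $f_R(x\,|\,y)<f+\eps/2$, and note that $\bx$ is determined by its $R$-names. For (b), choose $R$ so large that membership of $U$ follows from closeness on $B_R$. For each $\bz$, balance the colours by altering a small proportion of the heads. If $\rho$ respects the altered colours, then $\bz$ agrees with the $R$-names of $\bx=(z_v(e))_v$ outside a small proportion of vertices. So $\bx\in\O(U,\rho,\by)$, and each pair $(\rho,\bx)$ arises from at most $e^{\eps n/2}$ labellings.
\end{proof}

The second lemma says that, at the exponential scale, cut covers account for all pairs $(\rho,\by)$ with the right statistics. Let $\rmH(\delta)$ be the binary entropy, and let $Q_n:=n!^{2d}e^{-\rmH(\delta)n}$.

\begin{lem}\label{lem:fill}
Let $G$ be a surface group, and fix $\delta$. The following hold for all large $n$.
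\begin{itemize}
\item[a)] For every $\eps>0$, the law of $y$ under $\lambda_\delta$ has a neighbourhood $U_y$, defined by finitely many coordinates, such that at most $Q_ne^{\eps n}$ pairs $(\rho,\by)$ have $\by\in\O(U_y,\rho)$.
\item[b)] Suppose that $\bbP_n(\mathcal B)\geq2e^{-Kn}$, and that $\bbP\{(\t\s,1_D)\in\mathcal Z\}\geq3/4$ for every $\s\in\mathcal B\cap\cG_K$. Then $|\mathcal Z|\geq Q_ne^{-6Kn}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We again ignore arbitrarily small errors in exponents. There are $n!^{2d-1}e^{\rmH(\delta)n}$ choices for $\by$ and the generators other than $t$. Fix $L$. If $v$ is unmarked, let $\ell_a(v):=0$. Otherwise let $\ell_a(v)$ be the least $j\geq1$ such that $va^{-j}$ is marked, truncated at $L$. Define $\ell_{ac}$ in the same way using $ac$.

Since $a^{-j}b=b(ac)^{-j}$, we have $\ell_a(e)=\ell_{ac}(t)$ almost surely under $\lambda_\delta$. So $t$ must carry $\ell_a$ to $\ell_{ac}$ at almost all vertices, which leaves $n!\,e^{-n\rmH(\ell_a(e))}$ choices. The untruncated return time is geometric, with entropy $\rmH(\delta)/\delta$. Hence $\rmH(\ell_a(e))\to2\rmH(\delta)$ as $L\to\infty$.

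(b) We have $\bbP_n(\mathcal B\cap\cG_K)\geq e^{-Kn}$, and $|D|=\delta n+o(n)$ with high conditional probability. Now apply Lemma~\ref{lem:encode}.
\end{proof}

\begin{proof}[Proof of Theorem C]
We give the proof for surface groups. For free groups, take $y$ constant, $\lambda_\delta=\mu$, $\t\s=\s$ and $Q_n=n!^r$. The analogs of Lemmas~\ref{lem:transfer} and~\ref{lem:fill} are then trivial.

Let $f_\delta(\mu)$ be the quantity $f$ for $\lambda_\delta$. Consider the condition
\begin{equation}\label{eq:criterion}
f_\delta(\mu)\geq h_\delta(\mu)\quad\hbox{for all }\delta.
\end{equation}

\step{Part 1: if (ii) fails, then~\eqref{eq:criterion} holds} Fix $\delta$ and $\eps$. Choose $U_y$ by Lemma~\ref{lem:fill}(a). Then choose $R'$, large enough that $U_y$ depends only on $B_{R'}$, and $\t U$ by Lemma~\ref{lem:first-moment}(a). Shrink $\t U$ so that it projects into $U_y$. Summing over cells gives
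\[\sum_{(\rho,\by)}|\O(\t U,\rho,\by)|\leq Q_ne^{(f_\delta(\mu)+2\eps)n}.\]
Take $\t U'$ from Theorem~\ref{thm:A+}(ii), with a large constant. Since (ii) fails, Lemmas~\ref{lem:transfer}(a) and~\ref{lem:fill}(b) apply with $K=\eps$ for infinitely many $n$. They give at least $Q_ne^{-6\eps n}$ pairs with $\O(\t U',\rho,\by)\neq\emptyset$. At least half of these have non-exceptional $\rho$. So the sum above is at least $\frac12Q_ne^{(h_\delta(\mu)-7\eps)n}$. Let $\eps\downarrow0$.

\step{Part 2: \eqref{eq:criterion} implies (i)} Given $U$, choose $\delta$ and $\t U$ by Lemma~\ref{lem:transfer}(b). Choose $\t U_1$ and $\theta$ by~\eqref{eq:robust}, and then $\eps$ by concentration for permutations. Shrink $\t U_1$ so that Theorem~\ref{thm:A+}(i) holds for it with $\eps/3$. Take $U_y$ from Lemma~\ref{lem:fill}(a), and a large $R'$ from Lemma~\ref{lem:first-moment}(b), both with $\eps/3$.

Consider a cell whose frequencies are close to the law of $y_{B_{R'}}$. By~\eqref{eq:criterion}, we have $Z(\t U_1,\bw)\geq e^{(h_\delta(\mu)-\eps/3)n}$. The set $\M(\bw)$ has density $e^{-O(n)}$ among all actions, so the exceptional actions of Theorem~\ref{thm:A+}(i) contribute negligibly to this average. Every other action contributes at most $e^{(h_\delta(\mu)+\eps/3)n}$. Hence the actions with $\O(\t U_1,\rho,\by)\neq\emptyset$ have density at least $e^{-\eps n}$ in $\M(\bw)$.

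Let $\mathcal B:=\{\s:\O(U,\s)=\emptyset\}$ and $K:=\eps/10$. Suppose that $\bbP_n(\mathcal B)\geq2e^{-Kn}$ for some large $n$. Let $\mathcal Z$ be the set of pairs $(\t\s,1_D)$ that can arise from $\mathcal B$ and in which the statistics of $1_D$ are close to those of $y$. Lemma~\ref{lem:transfer}(a), for a constant process, and Lemma~\ref{lem:fill} show that $\mathcal Z$ has density at least $e^{-\eps n}$ in one of the cells just considered. By concentration and~\eqref{eq:robust}, some member of $\mathcal Z$ has $\O(\t U,\t\s,1_D)\neq\emptyset$. This contradicts Lemma~\ref{lem:transfer}(b).

\step{Part 3: products} The first two parts show that (i) and (ii) are complementary and that (i) is equivalent to~\eqref{eq:criterion}. The process $\lambda_\delta$ for $\mu\times\nu$ is the relatively independent joining over $y$ of those for $\mu$ and $\nu$. So each $f_R$ is additive, and $f_\delta(\mu\times\nu)\geq f_\delta(\mu)+f_\delta(\nu)$. Since $h_\delta$ is additive,~\eqref{eq:criterion} passes to products.
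\end{proof}

\begin{proof}[Proof of Corollaries C$_1$ and C$_2$]
Apply Theorem C and the Borel--Cantelli lemma to a countable base of open sets. Almost surely, every neighbourhood of a typical process contains an empirical distribution over $\s_n$ for all large $n$, and every other process has a neighbourhood that eventually contains none. The set of typical processes is closed and the space of processes is compact, so Corollary C$_1$ follows.

By Theorem B, it also follows that $\rmh_\S(\mu)$ is $\hord(\mu)$ for typical $\mu$ and $-\infty$ otherwise. A product is typical if and only if both factors are: one direction is part of Theorem C, and the other follows by projecting good models. So $\rmh_\S$ is additive, and~\eqref{eq:ps} gives $\rmh_\S^\m=\rmh_\S$.
\end{proof}

\end{document}
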